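\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\qed{\hfill \rule{.5em}{1em} \medskip}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cY}{{\mathcal Y}}
\begin{document}

\centerline{\Large{\bf The Yamabe invariant of $\CP_2\#\CP_2$}}

\vspace{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every conformal class on $\CP_2\#\CP_2$ has Yamabe constant
less than $12\sqrt2\,\pi$. The Yamabe invariant of this manifold therefore
equals $12\sqrt2\,\pi$, and no metric attains it.
\end{abstract}

\section{Introduction}

The {\it Yamabe invariant} \cite{kob,sch} of a compact smooth four-manifold
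$M$ is the supremum
\[
\cY(M)=\sup_{[g]}Y_{[g]}
\]
of the Yamabe constants of its conformal classes. It is positive exactly when
$M$ carries a metric of positive scalar curvature, and it is at most
$\cY(S^4)=8\sqrt6\,\pi$ \cite{aub}. Seiberg-Witten theory determines it for
all K\"ahler surfaces of non-negative Kodaira dimension \cite{leb99}, where
it is zero or negative. Positive values are much harder to compute, since a
metric of constant positive scalar curvature need not be a Yamabe minimizer.
For results in dimension three see \cite{bn,mwyz}.

Using the perturbed Seiberg-Witten equations, LeBrun showed that the
Fubini-Study metric realizes the Yamabe invariant of $\CP_2$. Gursky and
LeBrun then found a proof based on the $Spin_c$ Dirac operator, which also
gives bounds for connected sums.

\begin{theorem}
{\bf (LeBrun \cite{leb97} and Gursky, LeBrun \cite{gl})}
For $k=1,2,3$ the connected sum of $k$ copies of $\CP_2$ satisfies
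\[
12\sqrt2\,\pi\leq\cY(k\CP_2)\leq 4\pi\sqrt{2k+16}.
\]
\label{known}
\end{theorem}

The lower bound comes from Kobayashi's connected sum inequality \cite{kob}.
The upper bound is $4\sqrt2\,\pi$ times the length of the class
$(3,1,\dots,1)$, which is the shortest first Chern class of a $Spin_c$
structure with non-zero Dirac index. All entries of such a class must be odd,
so for $k\geq2$ no choice of $Spin_c$ structure closes the gap. To our
knowledge it has remained open, and $S^4$ and $\CP_2$ have been the only
simply connected four-manifolds whose Yamabe invariant is positive and known.

Here we settle the case $k=2$. We show in Theorem \ref{main} that
\[
\cY(\CP_2\#\CP_2)=12\sqrt2\,\pi
\]
and that the supremum is not attained. The cases $k\geq3$ remain open.

Our starting point is the work of T{\o}nnesen-Friedman \cite{tf}, who
studied K\"ahler Yamabe minimizers on ruled surfaces by applying LeBrun's
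estimate in both orientations. The manifold $\CP_2\#\CP_2$ has no orientation
reversing diffeomorphism. Still, spinors of both chiralities can be used once
they are coupled to a bundle of rank two. We produce a connection on such a
bundle and consider the normalized $L^2$ norm $x$ of its self-dual curvature.
If $Y_{[g]}\geq12\sqrt2\,\pi$, then a positive spinor forces $x<1$ while a
negative spinor forces $x\geq1$.

The connection comes from the non-abelian Seiberg-Witten equations of
Pidstrigach and Tyurin \cite{pt} and of Okonek and Teleman \cite{ot}. As they
proposed, we use the solution space as a cobordism starting at the
instantons. Since ordinary Donaldson invariants vanish on our manifold, we
count instantons with a 2-torsion class. Such classes go back to Donaldson
\cite{don}. Fintushel and Stern \cite{fs} used them to detect the gluing
parameter in a connected sum, and the non-spin case is treated in
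\cite{amr,sas}.

\section{Non-Abelian Seiberg-Witten Equations}

From now on $M=\CP_2\#\CP_2$ and
\[
\kappa=4\sqrt2\,\pi .
\]
Let $a_1,a_2$ be the standard basis of $H^2(M,\Z)$, so that
$a_i\cdot a_j=\delta_{ij}$. Given a metric $g$, let $W^\pm$ be the spinor
bundles of the $Spin_c$ structure with $c_1(\det W^+)=-a_1-a_2$, and fix a
unitary connection on $\det W^+$.

For $n\in\Z$ let $E_n$ be the Hermitian rank two bundle with
$\det E_n=(\det W^+)^{-1}$ and $c_2(E_n)=n$. A {\it connection on $E_n$} will
mean a unitary connection which induces the dual of the fixed connection on
the determinant. We have
\[
p_1(\mathfrak{su}(E_n))=c_1^2-4c_2=2-4n .
\]
A splitting $E_n=L_1\oplus L_2$ would give
$p_1=(c_1(L_1)-c_1(L_2))^2\geq0$. Hence for $n\geq1$ {\it every} connection on
$E_n$ is irreducible, and only constant scalars stabilize it.

A connection $A$ on $E_n$ and a line bundle $K$ with unitary connection give a
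Dirac operator
\[
D_{A,K}:\Gamma(W^+\otimes E_n\otimes K)\rightarrow
\Gamma(W^-\otimes E_n\otimes K).
\]
Since $M$ has signature $\tau=2$, the index theorem gives
\begin{equation}
{\rm ind}_{\mathbb C}\,D_{A,K}=c_1(K)^2+\frac{p_1-\tau}{4}=c_1(K)^2-n .
\label{index}
\end{equation}
We write $D_A$ when $K$ is trivial. Locally $W^\pm\otimes E_n$ is the tensor
product of an ordinary spinor bundle with an $SU(2)$ bundle. The product of
their quaternionic structures is a globally defined real structure, which
commutes with $D_A$ and with gauge transformations of determinant one. So
$D_A$ is the complexification of a real operator $D_A^\R$ of real index $-n$.

Let $H^\pm$ be the real bundle of endomorphisms of $W^\pm\otimes E_n$ spanned
by the products $\alpha\otimes\beta$ with $\alpha$ and $\beta$ Hermitian and
traceless. We give it the norm $|T|^2=\frac14{\rm tr}\,T^2$, so that the
products $\sigma_j\otimes\sigma_k$ of Pauli matrices form an orthonormal
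basis. For $\Phi\in W^\pm\otimes E_n\otimes K$ define $q(\Phi)\in H^\pm$ by
\[
\langle T,q(\Phi)\rangle=\langle T\Phi,\Phi\rangle
\qquad\mbox{for all }T\in H^\pm .
\]

\begin{lemma}
For spinors of either chirality,
$|\Phi|^2\leq|q(\Phi)|\leq\sqrt3\,|\Phi|^2$.
\label{pointwise}
\end{lemma}

\noindent{\bf Proof:}
In suitable unitary bases
$\Phi=\lambda\,e_1\otimes f_1+\mu\,e_2\otimes f_2$ with $\lambda,\mu\geq0$.
The matrix $\langle(\sigma_j\otimes\sigma_k)\Phi,\Phi\rangle$ is then diagonal
with entries $2\lambda\mu$, $-2\lambda\mu$ and $\lambda^2+\mu^2$. Thus
$|q(\Phi)|^2=|\Phi|^4+8\lambda^2\mu^2$, and
$0\leq4\lambda^2\mu^2\leq|\Phi|^4$.
\qed

Let $\rho$ denote Clifford multiplication, and normalize two-forms by
$|e^1\wedge e^2|=1$. A real form $\eta\in\Lambda^\pm$ acts trivially on
$W^\mp$, and $i\rho(\eta)$ has eigenvalues $\sqrt2\,|\eta|$ and
$-\sqrt2\,|\eta|$ on $W^\pm$. Let $F_A^0$ be the traceless part of the
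curvature of $A$ and put
\[
B_A^\pm=\frac4\kappa\,\rho(F_A^0)\big|_{W^\pm\otimes E_n}\in\Gamma(H^\pm).
\]
If locally $F_A^0=-\pi i\sum_k\beta_k\,\sigma_k$ with real two-forms
$\beta_k$, then $|B_A^\pm|^2=\sum_k|\beta_k^\pm|^2$. The $L^2$ norms
$\|B_A^\pm\|$ are therefore conformally invariant. The class $p_1$ is
represented by
$-\frac1{2\pi^2}{\rm tr}(F_A^0\wedge F_A^0)=\sum_k\beta_k\wedge\beta_k$, so
\begin{equation}
\|B_A^+\|^2-\|B_A^-\|^2=2-4n .
\label{cw}
\end{equation}

Now let $L$ be a Hermitian line bundle with $c_1(L)=2a_1$, equipped with a
unitary connection of curvature $F_L$. In the Weitzenb\"ock formula the
curvatures of $\det W^+$ and $\det E_n$ cancel. If $s$ is the scalar
curvature, then for $\Phi\in\Gamma(W^+\otimes E_n\otimes L)$ and
$\Psi\in\Gamma(W^-\otimes E_n)$ we get
\begin{align}
4\|D_{A,L}\Phi\|^2&=\int_M\Big(4|\nabla\Phi|^2+s|\Phi|^2
+\kappa\langle B_A^+,q(\Phi)\rangle
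+4\langle\rho(F_L)\Phi,\Phi\rangle\Big)d\mu,
\label{wplus}\\
4\|D_A^*\Psi\|^2&=\int_M\Big(4|\nabla\Psi|^2+s|\Psi|^2
+\kappa\langle B_A^-,q(\Psi)\rangle\Big)d\mu .
\label{wminus}
\end{align}

\begin{definition}
A monopole on $E_n$ is a connection $A$ on $E_n$ together with a section
$\Phi$ of $W^+\otimes E_n\otimes L$, possibly zero, such that
\[
D_{A,L}\Phi=0,\qquad B_A^+=q(\Phi).
\]
\end{definition}

In the usual notation the second equation reads
$\rho((F_A^0)^+)=\kappa\,(\Phi\otimes\Phi^*)_{00}$. Up to a constant rescaling
of $\Phi$ these are the $PU(2)$ monopole equations. Their solutions are gauge
equivalent to smooth ones and obey the following form of Uhlenbeck
compactness.

\begin{theorem}
{\bf (Feehan, Leness \cite{fl} and Teleman \cite{tel})}
Fix the metric and the connection on $L$. After gauge transformations of
determinant one, any sequence of monopoles on $E_n$ has a subsequence which
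either converges smoothly on $M$, or converges away from a finite set to a
smooth monopole on $E_{n'}$ for some $n'<n$.
\label{compact}
\end{theorem}

\section{A Mod 2 Instanton Invariant}

Let ${\mathcal A}$ be the space of $L^2_3$ connections on $E_2$, and let $\cG$
be the group of $L^2_4$ gauge transformations of determinant one. As there
are no reducible connections, $\cB={\mathcal A}/\cG$ is a Hilbert manifold.
The operators $D_A^\R$ have index $-2$, so $-1\in\cG$ acts trivially on their
determinant lines. These lines descend to a real line bundle
$\Lambda\rightarrow\cB$, and we set
\[
u=w_1(\Lambda)\in H^1(\cB,\Z_2).
\]
This class does not depend on the metric or on the connection on $\det W^+$,
since these choices form a connected space.

An {\it instanton} is a connection with $B_A^+=0$, that is, an anti-self-dual
connection on the $SO(3)$ bundle $\mathfrak{su}(E_n)$. Let $\cM_n(g)$ be the
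moduli space of instantons on $E_n$. It is empty for $n\leq0$ by (\ref{cw}),
and its expected dimension is
\[
-2p_1-3(1+b_+)=8n-13 .
\]
Uhlenbeck's theorem (\cite{dk}, Section 4.4) then has two consequences. The
condition $\cM_1(g)=\emptyset$ is open in $g$, and along a compact path of
metrics satisfying it the union of the spaces $\cM_2$ is compact.

Call $g$ {\it regular} if $\cM_1(g)$ is empty and $\cM_2(g)$ is cut out
transversally. In that case $\cM_2(g)$ is a closed three-manifold. By the
Freed-Uhlenbeck theorem (\cite{dk}, Section 4.3), transversality holds for
generic metrics and for generic paths of metrics. Since $\cM_1$ has expected
dimension $-5$, regular metrics are dense, and the moduli spaces of any two of
them are joined by a compact cobordism mapping to $\cB$.

\begin{example}{\rm (\cite{dk}, Section 4.1, and \cite{kot})}
An $SO(3)$ bundle over $\CP_2$ with $w_2\neq0$ has $p_1\equiv1$ modulo $4$. It
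can carry an instanton only if $p_1\leq-3$. For $p_1=-3$ the moduli space is
compact, has no reducible points and has expected dimension zero. For the
Fubini-Study metric it is a single transverse point, given by the stable
bundle $T\CP_2$. By cobordism it has an odd number of points whenever it is
transverse. The corresponding real Dirac operator has index
$(p_1-\tau)/4=-1$.
\label{plane}
\end{example}

\begin{lemma}
For every regular metric, $\langle u^3,[\cM_2(g)]\rangle=1$.
\label{odd}
\end{lemma}

\noindent{\bf Proof:}
By the cobordism above it is enough to treat one regular metric. On each copy
of $\CP_2$ choose a metric which is flat near a point and for which the moduli
space of Example \ref{plane} is transverse. Form the connected sum at these
points and let the neck shrink.

Measure the energy of an instanton by $-p_1$. As the neck shrinks, any
sequence of instantons subconverges, away from finitely many points, to a pair
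of instantons $(A_1,A_2)$ on the two summands, and the total energy does not
increase. Both limits have $w_2\neq0$, so each has energy at least $3$.
Instantons on $E_1$ have energy $2$, and so there are none when the neck is
small. Instantons on $E_2$ have energy $6$, so for them no energy is lost and
both limits have $p_1=-3$.

The $A_i$ are irreducible, isolated and unobstructed. The gluing theorem
(\cite{dk}, Sections 7.2 and 7.3) now says that for a small neck $\cM_2$ is
transverse and consists of one copy of $SO(3)$ for each pair $(A_1,A_2)$. The
number of pairs is odd. Since $H^*(SO(3),\Z_2)=\Z_2[x]/(x^4)$, it remains to
show that $\Lambda$ is non-trivial on each copy.

For $\gamma\in SU(2)$ let $A(\gamma)$ be obtained by flattening $A_1$ and
$A_2$ near the neck and identifying the two bundles there by $\gamma$. The
transformation $(1,-1)$, equal to $1$ on the first summand and to $-1$ on the
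second, takes $A(\gamma)$ to $A(-\gamma)$. The resulting map
$SO(3)\rightarrow\cB$ is homotopic to the inclusion of our copy of $SO(3)$.
Excision (\cite{dk}, Section 7.1) gives isomorphisms
\[
\det D^\R_{A(\gamma)}\cong\det D^\R_{A_1}\otimes\det D^\R_{A_2}
\]
depending continuously on $\gamma$. They are constructed with cut-off
functions and hence commute with $(1,-1)$. Since $D^\R_{A_2}$ has odd index,
$(1,-1)$ acts on the right hand side by $-1$. Thus $\Lambda$ restricts to the
non-trivial bundle $SU(2)\times_{\pm1}\R$.
\qed

We shall need no transversality theorem for monopoles. Instead we use the
following standard construction (see e.g.\ \cite{bru}). Let $S$ be a Fredholm
section, of index $d$, of a Hilbert bundle over a Hilbert manifold
${\mathcal X}$, and suppose that its zero set is compact. A small generic
finite rank perturbation of $S$ near that set vanishes on a closed
$d$-manifold, and this defines a class $[S]\in H_d({\mathcal X},\Z_2)$. It has
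the following properties.
\begin{itemize}
\item[(a)] The class is zero if $S$ has no zeros. It is unchanged by a
homotopy of Fredholm sections whose total zero set is compact.
\item[(b)] Adding a section of a real line bundle as an extra equation caps
$[S]$ with the first Stiefel-Whitney class of that bundle.
\item[(c)] If $S=(S',S'')$ with $S'$ transverse to zero, then $[S]$ is the
image of the class of $S''$ restricted to the zero set of $S'$.
\end{itemize}

\begin{theorem}
For every metric $g$ on $M$ and every unitary connection on $L$ there is a
monopole on $E_n$ for some $n\leq1$.
\label{exist}
\end{theorem}

\noindent{\bf Proof:}
Suppose there is none. An instanton is a monopole with $\Phi=0$, so in
particular $\cM_1(g)=\emptyset$.

As in \cite{km}, we separate the length of the spinor from its direction. Let
${\mathcal S}$ be the set of $L^2_3$ sections $\phi$ of
$W^+\otimes E_2\otimes L$ with $L^2$ norm one. The group $S^1\cdot\cG$ acts
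freely on ${\mathcal A}\times{\mathcal S}$. The quotient $\cP$ is a Hilbert
manifold, and it fibers over $\cB$ with infinite dimensional complex
projective spaces as fibers. For $r\geq0$ the formula
\[
S_r(A,\phi)=\big(B_A^+-r\,q(\phi),\;D_{A,L}\phi\big)
\]
defines a Fredholm section of a Hilbert bundle over $\cP$. By (\ref{index})
the operator $D_{A,L}$ has complex index $2$, so $S_r$ has index $3+4-2=5$.

We claim that the total zero set in $[0,\infty)\times\cP$ is compact. If
$S_{r_i}(A_i,\phi_i)=0$, then $(A_i,\sqrt{r_i}\,\phi_i)$ is a monopole on
$E_2$. Our assumption excludes the second alternative of Theorem
\ref{compact}. So after passing to a subsequence and changing gauge, $A_i$ and
$\sqrt{r_i}\,\phi_i$ converge smoothly. In particular $r_i$ converges. The
$\phi_i$ have norm one and satisfy $D_{A_i,L}\phi_i=0$, so they subconverge by
elliptic estimates. This proves the claim. It follows that $S_r$ has no zeros
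for large $r$, and (a) gives
\begin{equation}
[S_0]=0\in H_5(\cP,\Z_2).
\label{zero}
\end{equation}

We now compute $[S_0]$ in another way. Join $g$ to a regular metric by a path
so short that $\cM_1$ stays empty, and identify the bundles along the path.
The union of the spaces $\cM_2$ is compact, and hence so is the union of the
zero sets of $S_0$. By (a) we may therefore assume in this computation that
$g$ is regular.

Choose a line bundle $K$ with $c_1(K)=a_1$ and a connection on it. The
operators $D_{A,K}$ have complex index $-1$, so the constant scalars act on
their determinant lines with weight $-1$. These lines descend to a complex
line bundle on $\cP$ which has degree $\pm1$ on each projective line in a
fiber. Let $h\in H^2(\cP,\Z_2)$ be its first Chern class modulo $2$.

Next choose three sections of $\Lambda$ whose common zeros on $\cM_2(g)$ are
transverse. By Lemma \ref{odd} these zeros are points $[A_1],\dots,[A_m]$ with
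$m$ odd. By (b) and (c), $u^3\cap[S_0]$ is the sum over $j$ of the classes of
the sections $\phi\mapsto D_{A_j,L}\phi$ on the fibers over the $[A_j]$. Deform
$D_{A_j,L}$ to a surjective operator by adding a complex linear operator of
finite rank. The kernel then has complex dimension two, so by (a) the $j$-th
class is that of a projective line. Therefore
\[
\langle u^3h,[S_0]\rangle=m=1\in\Z_2 ,
\]
which contradicts (\ref{zero}).
\qed

\section{The Yamabe Constant}

If $\hat g=v^2g$ with $v>0$, then the scalar curvature of $\hat g$ is
$\hat s=v^{-3}(6\Delta+s)v$, where $\Delta=d^*d$. The pointwise norm of a
two-form is multiplied by $v^{-2}$.

\begin{definition}
The Yamabe constant of the conformal class $[g]$ is
\[
Y_{[g]}=\inf_{v>0}\frac{\int_M(6|dv|^2+sv^2)\,d\mu}
{\left(\int_Mv^4\,d\mu\right)^{1/2}} .
\]
\end{definition}

The next lemma turns a bound on $Y_{[g]}$ into a pointwise bound on scalar
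curvature. The method is that of Gursky and LeBrun \cite{gl}.

\begin{lemma}
Let $f\geq0$ be a Lipschitz function with $\|f\|\leq Y_{[g]}$. Then there is a
smooth metric $\hat g=v^2g$ with $\hat s\geq v^{-2}f$. If $\|f\|<Y_{[g]}$, the
inequality can be made strict everywhere.
\label{gauge}
\end{lemma}

\noindent{\bf Proof:}
Let $\lambda$ be the lowest eigenvalue of $6\Delta+s-f$ and let $v_0>0$ be an
eigenfunction. It is of class $C^2$ by Schauder theory. The Cauchy-Schwarz
inequality gives
\[
\lambda\|v_0\|^2=\int_M(6|dv_0|^2+sv_0^2-fv_0^2)\,d\mu
\geq(Y_{[g]}-\|f\|)\,\|v_0^2\|\geq0 .
\]
If $\lambda>0$, any smooth $v$ close enough to $v_0$ in $C^2$ satisfies
$(6\Delta+s)v>fv$. If $\lambda=0$, then $\|f\|=Y_{[g]}$ and $v_0$ attains the
infimum defining $Y_{[g]}$. It then solves the Yamabe equation, so it is
smooth and we take $v=v_0$.
\qed

Applied to negative spinors this gives a lower bound for the curvature of any
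connection on $E_1$.

\begin{lemma}
Every smooth connection $A$ on $E_1$ satisfies
$Y_{[g]}\leq\sqrt3\,\kappa\,\|B_A^-\|$.
\label{negative}
\end{lemma}

\noindent{\bf Proof:}
Otherwise Lemma \ref{gauge} gives a metric in $[g]$ for which
$s>\sqrt3\,\kappa\,|B_A^-|$ everywhere. By (\ref{index}) the operator $D_A$ of
this metric has index $-1$, so there is a spinor $\Psi\neq0$ with
$D_A^*\Psi=0$. But (\ref{wminus}) and Lemma \ref{pointwise} then give
\[
0\geq\int_M\big(s-\sqrt3\,\kappa\,|B_A^-|\big)|\Psi|^2\,d\mu>0 ,
\]
which is impossible.
\qed

We now come to the main result.

\begin{theorem}
Every conformal class on $\CP_2\#\CP_2$ satisfies $Y_{[g]}<12\sqrt2\,\pi$.
Consequently
\[
\cY(\CP_2\#\CP_2)=12\sqrt2\,\pi ,
\]
and the supremum is not attained.
\label{main}
\end{theorem}

\noindent{\bf Proof:}
By the lower bound in Theorem \ref{known} it suffices to prove the first
statement. Suppose that $Y_{[g]}\geq12\sqrt2\,\pi=3\kappa$.

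Let $\omega$ be the harmonic representative of $a_1$, which depends only on
$[g]$. Since $b_-=0$ it is self-dual, and so $\|\omega\|^2=a_1\cdot a_1=1$. By
Lemma \ref{gauge} we may choose $g$ in its conformal class so that
\[
s\geq3\kappa\,|\omega| .
\]
Since $c_1(L)=2a_1$, we can give $L$ a connection with $F_L=-4\pi i\,\omega$.
Then $\rho(F_L)$ has eigenvalues $\pm\kappa|\omega|$ on $W^+$.

By Theorem \ref{exist} there is a monopole $(A,\Phi)$ on $E_n$ with $n\leq1$.
Inserting it into (\ref{wplus}) we obtain
\[
4\|\nabla\Phi\|^2+\kappa\|B_A^+\|^2
\leq\int_M(4\kappa|\omega|-s)|\Phi|^2\,d\mu
\leq\kappa\int_M|\omega|\,|\Phi|^2\,d\mu .
\]
Lemma \ref{pointwise} gives $|\Phi|^2\leq|q(\Phi)|=|B_A^+|$. Together with the
Cauchy-Schwarz inequality this yields
\begin{equation}
\frac4\kappa\|\nabla\Phi\|^2+\|B_A^+\|^2
\leq\int_M|\omega|\,|\Phi|^2\,d\mu
\leq\big\|\,|\Phi|^2\big\|\leq\|B_A^+\| .
\label{chain}
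\end{equation}
Hence $\|B_A^+\|\leq1$.

Assume that $\|B_A^+\|=1$. Then equality holds throughout (\ref{chain}), so
$\Phi$ is parallel and $|\omega|=|\Phi|^2$ is a non-zero constant. A nowhere
vanishing self-dual two-form defines an almost-complex structure compatible
with the orientation. Its first Chern class would satisfy
$c_1^2=2\chi+3\tau=14$. This is impossible, because $14$ is not a sum of two
squares. Thus $\|B_A^+\|<1$.

Equation (\ref{cw}) now gives
\[
0\leq\|B_A^-\|^2=\|B_A^+\|^2+4n-2<4n-1 .
\]
Since $n\leq1$, it follows that $n=1$ and $\|B_A^-\|^2<3$. By Lemma
\ref{negative},
\[
Y_{[g]}\leq\sqrt3\,\kappa\,\|B_A^-\|<3\kappa ,
\]
contrary to our assumption.
\qed

\end{document}
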